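\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand\T{\mathcal T}
\newcommand\B{\mathcal B}
\newcommand\St{\mathcal S}
\newcommand\Sph{\mathbb S^2}
\newcommand\Z{\mathbb Z}
\newcommand\HH{\mathbb H}
\DeclareMathOperator\Mod{Mod}
\DeclareMathOperator\sys{sys}
\DeclareMathOperator\dep{depth}
\DeclareMathOperator\dist{dist}

\begin{document}

\title{Peak reduction for Thurston maps and the complexity of Thurston equivalence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for fixed degree and fixed number of marked points, Thurston equivalence of postcritically finite branched covers of the sphere can be decided in time polynomial in the size of a piecewise linear description. The same holds for deciding whether a cover is equivalent to a rational map. The algorithms come from a peak reduction theorem: two equivalent covers of size at most $L$ are joined by a chain of conjugations in which every cover and every conjugator has size at most $L^C$. The proof follows the displacement function of Thurston's pullback map through the invariant strata of the augmented Teichm\"uller space. We also bound the length of a shortest Thurston obstruction, uniformly in the degree and the number of marked points.
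\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Thurston's characterization theorem \cite{DH} says that a postcritically finite branched cover of the sphere with hyperbolic orbifold is equivalent to a rational map exactly when no multicurve obstructs it. The criterion involves infinitely many multicurves, and the equivalence relation involves infinitely many mapping classes. Two questions therefore come with the theorem. How far must one search for an obstruction? How hard is it to decide whether two covers are equivalent? The second question includes Hubbard's twisted rabbit problem \cite{BN}.

Both problems are known to be decidable. Bonnot, Braverman and Yampolsky \cite{BBY} treated equivalence to a rational map. Pilgrim's canonical obstruction \cite{P} was described by Selinger \cite{S1,S2} by means of the augmented Teichm\"uller space, and was computed by Selinger and Yampolsky \cite{SY}. Decidability of Thurston equivalence in general is due to Bartholdi and Dudko \cite{BD1,BD2} and to Rafi, Selinger and Yampolsky \cite{RSY}. More direct procedures exist for polynomials \cite{N,BLMW} and for maps with four postcritical points \cite{FPP,BDP}. The general algorithms contain searches with no stated bound, and as far as we know no estimate of any kind has been proved for their running time.

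We describe a cover $f$ by drawing a fixed triangulation of the marked sphere together with its preimage. The size $\|f\|$ is the least number of cells in such a diagram (see Section~\ref{sec:def}).

\begin{theorem}\label{thm:alg}
Fix $d\ge2$ and $n\ge4$. For Thurston maps of degree $d$ with $n$ marked points, each of the following can be done in time polynomial in the size of the given diagrams.
\begin{enumerate}
\item[i.] Decide whether two maps are Thurston equivalent, and if so find an equivalence.
\item[ii.] Compute a normal form which is a complete invariant of Thurston equivalence.
\item[iii.] Decide whether a map is equivalent to a rational map.
\item[iv.] Find a Thurston obstruction of an obstructed map which is not a $(2,2,2,2)$-map.
\end{enumerate}
\end{theorem}

In parts i--iii there is no assumption on the orbifold, on obstructions or on expansion. The algorithms search through small conjugates of the given map, in the manner of Whitehead's algorithm for free groups and Garside's for braids. They are correct because of the following theorem. We write $f^g=g^{-1}\circ f\circ g$.

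\begin{theorem}[Peak reduction]\label{thm:peak}
For all $d\ge2$ and $n\ge 4$ there is a constant $C$ with the following property. If $f$ and $f'$ are equivalent Thurston maps of degree $d$ with $n$ marked points and of size at most $L$, then there is a chain
\[
f=f_0,\ f_1=f_0^{g_1},\ \dots,\ f_s=f_{s-1}^{g_s}=f'
\]
in which $s$, all $\|f_j\|$ and all $\|g_j\|$ are at most $L^C$.
\end{theorem}

Two limitations should be stated. The exponent $C$, which is built into the algorithms, depends on $d$ and $n$, and we have not estimated it. Also, composing with a word of length $\ell$ in Dehn twists can increase the size exponentially in $\ell$. Measured by $\ell$, our running time is $e^{O(\ell)}$, and we do not know whether it can be made polynomial.

For the search for an obstruction we also have a bound in which the dependence on $d$ and $n$ is explicit. Here $\sigma_f$ is Thurston's pullback map on the Teichm\"uller space $\T$.

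\begin{theorem}\label{thm:eff}
There is an absolute constant $c$ with the following property. Let $f$ be a Thurston map of degree $d\ge2$ with $n\ge4$ marked points which is not a $(2,2,2,2)$-map. Let $D\ge1$, and let $x\in\T$ have systole at least $e^{-D}$ and satisfy $\dist(x,\sigma_f x)\le D$. Put $R=\exp((dn)^cD)$. Then either $\sigma_f$ has a fixed point within distance $R$ of $x$, or $f$ has a Thurston obstruction whose curves have hyperbolic length at most $e^R$ at $x$.
\end{theorem}

The proofs use the displacement $\dist(x,\sigma_fx)$, as in Bers' proof of the classification of mapping classes \cite{Be} and its adaptation to Thurston maps in \cite{BMW}. Small conjugates of $f$ correspond to points which have small displacement and are not deep in the thin part. Thurston iteration never increases displacement, but for an obstructed map it may go arbitrarily deep. We stop it at depth $O(\log L)$, where an obstruction is already short, and continue in the corresponding boundary stratum. Moving in a stratum forgets the Dehn twists about the pinched curves. We recover them as labels on a graph of polynomial size, and keep them small by rearranging cycles in that graph.

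Cutting along the canonical obstruction, and treating the twists by linear algebra, are ideas from \cite{SY,BD2,RSY}. What is new is that the whole reduction can be carried out among maps of polynomial size.

Sections \ref{sec:def}--\ref{sec:strata} fix notation and recall the results we use. Section~\ref{sec:tech} estimates short curves along an orbit. Section~\ref{sec:low} studies points of small displacement, and Section~\ref{sec:lift} turns paths in a stratum into chains of conjugations. The theorems are proved in Sections \ref{sec:proofs} and \ref{sec:eff}.

\section{Basic definitions}\label{sec:def}

Let $P\subset\Sph$ be a set of $n\ge4$ marked points. A \emph{Thurston map} is an orientation-preserving branched cover $f\colon\Sph\to\Sph$ of degree $d\ge2$ such that $P$ contains $f(P)$ and all critical values. We identify $f$ with $f\circ\phi$ when $\phi$ is isotopic to the identity relative to $P$, and denote the set of Thurston maps of degree $d$ by $\B$.

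Let $\Mod$ be the mapping class group of $(\Sph,P)$ and $G$ its pure subgroup. They act on $\B$ by composition on either side. Two maps are \emph{Thurston equivalent} if $f'=f^g$ for some $g\in\Mod$.

Except in Section~\ref{sec:eff}, the letter $C$ denotes constants depending only on $d$ and $n$, which may change from line to line. The letter $c$ denotes absolute constants. The parameters $D$ and $E$ are always at least $1$.

Fix a triangulation $\Delta$ of $\Sph$ with vertex set $P$. A \emph{diagram} of $f$ is the planar graph $\Delta\cup f^{-1}(\Delta)$, in general position away from $P$, with every cell of $f^{-1}(\Delta)$ labelled by its image. The \emph{size} $\|f\|$ is the least number of cells in a diagram of $f$. The same definition applies to mapping classes.

\begin{proposition}\label{prop:code}
There are finitely many maps $b_1,b_2,\ldots\in\B$ such that every $f\in\B$ is uniquely of the form $b_ig$ with $g\in G$. Moreover $C^{-1}\|g\|\le\|b_ig\|\le C\|g\|$. There are at most $\Lambda^C$ maps and mapping classes of size at most $\Lambda$, for $\Lambda\ge2$. Listing them, conjugating, and testing equality take polynomial time.
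\end{proposition}

\begin{proof}
Two maps differ by precomposition with an element of $G$ if and only if their labelled complexes $f^{-1}(\Delta)$ are isomorphic by an isomorphism fixing $P$. There are finitely many such complexes. The isomorphism is unique, since a nontrivial deck transformation fixes at most two points.

A diagram of $f$ thus gives $i$, together with a drawing of $g(\Delta)$ on $b_i^{-1}(\Delta)$. Passing between drawings on $b_i^{-1}(\Delta)$ and drawings on $\Delta$ changes the number of crossings by a bounded factor. Removing bigons puts $g(\Delta)$ in normal position with respect to $\Delta$. The normal coordinates of its edges are a bounded number of integers of size $O(\|g\|)$, and they determine $g$. All remaining assertions follow by drawing and overlaying these graphs.
\end{proof}

A \emph{curve} is an isotopy class of essential, nonperipheral simple closed curves in $\Sph\setminus P$. For curves $\alpha,\gamma$ put
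\[
M(\gamma,\alpha)=\sum\frac1{\deg(f\colon\gamma'\to\alpha)},
\]
where $\gamma'$ runs over the components of $f^{-1}(\alpha)$ isotopic to $\gamma$. If $M(\gamma,\alpha)>0$ we call $\gamma$ a \emph{preimage} of $\alpha$.

A multicurve $\Gamma$ is \emph{invariant} if it contains all preimages of its curves. It is \emph{completely invariant} if, in addition, each of its curves is a preimage of one of them. An invariant multicurve is a \emph{Thurston obstruction} if the matrix $M_\Gamma=(M(\gamma,\alpha))_{\gamma,\alpha\in\Gamma}$ has spectral radius at least $1$.

A \emph{simple obstruction} is an invariant multicurve in which every curve is an iterated preimage of a curve from an irreducible block of $M_\Gamma$ with spectral radius at least $1$. We count the empty multicurve as a simple obstruction. Simple obstructions are completely invariant, and every Thurston obstruction contains a nonempty one.

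These notions also make sense for homeomorphisms. Finally, a \emph{$(2,2,2,2)$-map} is a Thurston map whose orbifold has that signature. It has four postcritical points, and it lifts to a cover of a torus. Its \emph{matrix} is the action of the lift on homology, an integer $2\times2$ matrix defined up to sign and conjugacy \cite[\S9]{DH}.

\section{Teichm\"uller space and Thurston iteration}\label{sec:teich}

Let $\T$ be the Teichm\"uller space of $(\Sph,P)$, with the Teichm\"uller metric $\dist=\frac12\log K$. Pulling back complex structures by $f$ defines a $1$-Lipschitz map $\sigma_f\colon\T\to\T$. The same construction applies to a cover between two different marked spheres. For $g\in\Mod$ we have $\sigma_{fg}=g^{-1}\sigma_f$ and $\sigma_{f^g}=g^{-1}\sigma_fg$.

Fix a base point $o\in\T$ and put
\[
\delta_f(x)=\dist(x,\sigma_fx),\qquad |f|=\delta_f(o),\qquad |g|=\dist(o,go),\qquad \dep(x)=\dist(x,Go).
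\]
Thus $|f^g|=\delta_f(go)$. A point $x$ is \emph{$E$-low} for $f$ if $\delta_f(x)\le E$ and $\dep(x)\le E$. A path is $E$-low if all its points are. A point within distance $r$ of an $E$-low point is $(E+2r)$-low.

If $z$ lies on the geodesic segment $[x,\sigma_fx]$, then
\begin{equation}\label{eq:seg}
\delta_f(z)\le\dist(z,\sigma_fx)+\dist(x,z)=\delta_f(x).
\end{equation}
So the displacement is at most $\delta_f(x)$ along the whole \emph{orbit path} $\bigcup_{k\ge0}[\sigma_f^kx,\sigma_f^{k+1}x]$.

We write $\ell_x(\gamma)$ for hyperbolic length and $\sys(x)$ for the least length of a curve. Lengths at $x$ and $x'$ differ by a factor of at most $e^{2\dist(x,x')}$. Distinct curves shorter than $1$ are disjoint.

We use Minsky's product regions theorem \cite{M}. It provides $\varepsilon_0\in(0,1)$ such that, on the set where a multicurve $\Gamma$ has lengths at most $\varepsilon_0$, Fenchel--Nielsen coordinates identify the Teichm\"uller metric, up to an additive constant, with a supremum metric. The factors are the Teichm\"uller spaces of the complementary pieces and one hyperbolic plane for each curve of $\Gamma$.

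\begin{proposition}\label{prop:facts}
\begin{enumerate}
\item[i.] $C^{-1}\log\|f\|-C\le|f|\le C\log\|f\|+C$, for Thurston maps and for mapping classes.
\item[ii.] $C^{-1}\log(1/\sys x)-C\le\dep(x)\le C\log^+(1/\sys x)+C$.
\item[iii.] For every $x$ there is $g\in G$ with $\dist(x,go)\le C(1+\dep x)$ such that all curves shorter than $\varepsilon_0$ at $x$ have length at most $C$ at $go$.
\item[iv.] If $F$ is a cover between marked spheres, of bounded degree and with boundedly many marked points, then $\dep(\sigma_Fx)\le\dep(x)+C$.
\end{enumerate}
\end{proposition}

\begin{proof}
On the fixed surface $o$, the extremal length of a curve is comparable to the square of its number of crossings with $\Delta$. Kerckhoff's formula \cite{K} then gives i for mapping classes, and $|b_ig|=|g|+O(1)$ gives it for maps.

For ii and iii, increase to $\varepsilon_0$ the Fenchel--Nielsen length of each curve shorter than $\varepsilon_0$. By Minsky's theorem this moves $x$ by at most $\frac12\log^+(1/\sys x)+C$. The new point has systole bounded below, so it has bounded depth by Mumford compactness.

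For iv, the covers $g^{-1}F$ fall into finitely many classes up to precomposition with pure mapping classes. So the points $\sigma_F(go)$ have bounded depth, and $\sigma_F$ is $1$-Lipschitz.
\end{proof}

We write $f\sim_Ef'$ if there is a chain as in Theorem~\ref{thm:peak} with all $|f_j|\le E$ and all $|g_j|\le E$. By Propositions \ref{prop:code} and \ref{prop:facts}, there are at most $e^{CE}$ maps with $|f|\le E$.

\section{Invariant strata of the augmented Teichm\"uller space}\label{sec:strata}

Pinching a multicurve $\Gamma$ gives a noded sphere. Its components $S_a$ are spheres marked by points of $P$ and by nodes. There are fewer than $n$ of them, each with at most $n$ marked points. The corresponding stratum of the augmented Teichm\"uller space is $\St_\Gamma=\prod_a\T(S_a)$. We give it the supremum metric and a base point $o_\Gamma$. Depth in $\St_\Gamma$ is the distance to the orbit of $o_\Gamma$ under the product $G_\Gamma$ of the pure mapping class groups of the $S_a$.

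Suppose that $\Gamma$ is completely invariant for $f$. Then $f$ induces a map $a\mapsto\varphi(a)$ on components, and branched covers $f_a\colon S_a\to S_{\varphi(a)}$ of degree at most $d$ respecting the marked points. The extension of $\sigma_f$ to the stratum \cite{S1} is
\[
(\sigma_{f,\Gamma}\,s)_a=\sigma_{f_a}(s_{\varphi(a)}).
\]
Low points of $\St_\Gamma$ are defined using this map. Each $\varphi$-periodic component has a \emph{first-return map}. It is a homeomorphism or a Thurston map, of degree at most $d^n$.

Call a self-map $F$ of a marked sphere \emph{geometric} if the sphere has three marked points, or if one of the following holds.
\begin{enumerate}
\item[(G1)] $F$ is a periodic or pseudo-Anosov mapping class.
\item[(G2)] $F$ is a Thurston map which has no obstruction and is not a $(2,2,2,2)$-map.
\item[(G3)] $F$ is a $(2,2,2,2)$-map, the eigenvalues of its matrix are equal or are not integers, and every curve of every simple obstruction splits the postcritical set into two pairs.
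\end{enumerate}
In case (G2), $\sigma_F$ has a unique fixed point and all orbits converge to it. This is Thurston's theorem with marked points \cite{DH,BCT}.

The \emph{canonical obstruction} $\Gamma_f$ consists of the curves whose lengths tend to zero along the orbits of $\sigma_f$ \cite{P}. We use the following characterization.

\begin{theorem}[Selinger \cite{S1,S2}]\label{thm:sel}
The multicurve $\Gamma_f$ is the unique minimal simple obstruction for which every first-return map of degree at least $2$ is geometric. In particular, $f$ is geometric if and only if $\Gamma_f$ is empty.
\end{theorem}

For each first-return map along $\Gamma_f$ which is a homeomorphism, add to $\Gamma_f$ its canonical reduction system and all iterated preimages of that system. Call the resulting multicurve $\Gamma^*(f)$.

\begin{proposition}\label{prop:star}
The multicurve $\Gamma^*(f)$ is a simple obstruction, and all its first-return maps are geometric. It is contained in every simple obstruction with this property. Moreover $\Gamma^*(f^g)=g^{-1}\Gamma^*(f)$.
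\end{proposition}

\begin{proof}
The new curves do not enter the periodic components with first-return maps of degree at least $2$. Cutting a mapping class along its canonical reduction system leaves periodic and pseudo-Anosov first-return maps, and every invariant multicurve with that property contains the canonical system \cite{BLM}. The assertions now follow from Theorem~\ref{thm:sel} and the naturality of the construction.
\end{proof}

A stratum can be studied one first-return map at a time. Choose one component in each cycle of $\varphi$. Call these components \emph{principal}, and let $F_a$ be their first-return maps. Given points $x_a\in\T(S_a)$ for the principal components, define $s=\iota(x)\in\St_\Gamma$ by $s_a=x_a$ for principal $a$, and $s_b=\sigma_{f_b}(s_{\varphi(b)})$ for all other $b$.

\begin{proposition}\label{prop:iota}
If each $x_a$ is $E$-low for $F_a$, then $\iota(x)$ is $CE$-low. If $s\in\St_\Gamma$ is $E$-low, then its principal coordinates $x_a$ are $nE$-low for $F_a$, and $\dist(s,\iota(x))\le nE$.
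\end{proposition}

\begin{proof}
The map $\sigma_{f,\Gamma}$ changes only the principal coordinates of $\iota(x)$, and it replaces $x_a$ by $\sigma_{F_a}x_a$. The depth is bounded by Proposition~\ref{prop:facts}.iv. For the second assertion, follow $\varphi$ from a component to its first principal image, and add the fewer than $n$ displacements along the way.
\end{proof}

\section{Technical background}\label{sec:tech}

In this section $F$ is a Thurston map or a homeomorphism, of degree $r\ge1$ and with $m\ge4$ marked points. We write $\sigma=\sigma_F$ and $y_x(\gamma)=1/\ell_x(\gamma)$.

If $\gamma$ is a preimage of $\alpha$, then $y_{\sigma x}(\gamma)\ge y_x(\alpha)/r$ by the Schwarz lemma. In the other direction, \cite[Theorem 7.1]{DH} gives
\begin{equation}\label{eq:DH}
y_{\sigma x}(\gamma)\le2+rm+\sum_{\alpha:\ y_x(\alpha)>1}M(\gamma,\alpha)\,y_x(\alpha).
\end{equation}
The coefficients $M(\gamma,\alpha)$ in this sum add up to at most $rm$. The next two propositions are quantitative forms of arguments from \cite{DH}.

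\begin{proposition}\label{prop:gap}
Let $\delta_F(x)\le D$ and $\theta\ge1$, and put $B=4rm\,e^{2D}$. There is a completely invariant multicurve, possibly empty, which contains every curve with $y_x>\theta B^m$ and only curves with $y_x>\theta$.
\end{proposition}

\begin{proof}
At most $m-3$ curves have $y_x>1$. So for some $0\le j<m$, no value of $y_x$ lies in $(\theta B^j,\theta B^{j+1}]$. Let $\Gamma$ consist of the curves with $y_x>\theta B^{j+1}$.

If $\gamma$ is a preimage of $\alpha\in\Gamma$, then $y_x(\gamma)\ge e^{-2D}y_x(\alpha)/r>\theta B^j$, so $\gamma\in\Gamma$. If $\gamma$ is not a preimage of any curve of $\Gamma$, then \eqref{eq:DH} gives $y_x(\gamma)\le e^{2D}\cdot4rm\,\theta B^j$, so $\gamma\notin\Gamma$.
\end{proof}

We say that an obstruction is \emph{$\theta$-visible} at $x$ if some nonempty simple obstruction has all its curves shorter than $1/\theta$ at $x$.

\begin{proposition}\label{prop:orbit}
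Let $\delta_F(x)\le D$, $\sys x\ge e^{-D}$ and $\theta\ge1$. If no obstruction is $\theta$-visible at $x,\sigma x,\dots,\sigma^{k-1}x$, then
\[
\sys(\sigma^kx)\ge\exp\bigl(-(rm)^c(D+\log\theta)\bigr).
\]
\end{proposition}

\begin{proof}
Write $y_j=y_{\sigma^jx}$, and let $\Gamma_j$ be the multicurve given by Proposition~\ref{prop:gap} at $\sigma^jx$. For $j<k$ the matrix $M_{\Gamma_j}$ has spectral radius less than $1$, since otherwise an obstruction would be visible. By \eqref{eq:DH},
\[
y_{j+1}(\gamma)\le b+\sum_{\alpha\in\Gamma_j}M(\gamma,\alpha)\,y_j(\alpha),\qquad b=2+rm+rm\,\theta B^m .
\]
Substitute this inequality into itself. The terms with $i$ factors $M(\cdot,\cdot)$ come from sequences of successive preimages that start in $\Gamma_{k-i}$. By invariance, these sequences stay in $\Gamma_{k-i}$. Hence
\[
y_k(\gamma)\le\max(b,e^D)\Bigl(1+\sum_{i=1}^k\|M_{\Gamma_{k-i}}^{\,i}\|\Bigr),
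\]
where the norm is the largest row sum.

Let $M$ be one of these matrices. Its entries lie in $\frac1{r!}\Z\cap[0,r]$, and it has fewer than $m$ rows. By Cramer's rule, the vector $v=(I-M)^{-1}\mathbf 1=\sum_iM^i\mathbf 1$ has entries between $1$ and $V=\exp((rm)^c)$. Since $Mv=v-\mathbf1\le(1-1/V)v$, we get $\|M^i\|\le V(1-1/V)^i$. Therefore $y_k(\gamma)\le\max(b,e^D)V^2$.
\end{proof}

\section{Points of small displacement}\label{sec:low}

Now let $F$ be a homeomorphism or a Thurston map, of degree at most $d^n$ and with at most $n$ marked points. We keep writing $\sigma=\sigma_F$ and $\T$ for its Teichm\"uller space. If $F$ is not geometric, we will find a low path to a short obstruction. If it is geometric, we will join any two low points by a low path.

\begin{proposition}\label{prop:bers}
Let $F$ be a homeomorphism, and let $U$ be a component of $\{\delta_F<E\}$ on which the depth is bounded. Then either $F$ is periodic, or $F$ is pseudo-Anosov and $U$ contains its axis.
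\end{proposition}

\begin{proof}
Take a sequence $x_j\in U$ minimizing $\delta_F$, and pure mapping classes $g_j$ such that $g_j^{-1}x_j$ is bounded. The conjugates $F^{g_j}$ have bounded size. After passing to a subsequence, they are all equal and $g_j^{-1}x_j$ converges.

Then $z_j=g_jg_1^{-1}$ commutes with $F$, and $z_j^{-1}x_j$ converges to a point $x_*$ with $\delta_F(x_*)=\inf_U\delta_F$. Components of $\{\delta_F<E\}$ are open and are permuted by the $z_j$. So $x=z_jx_*$ lies in $U$ for large $j$, and $\delta_F$ attains its infimum over $U$ at $x$.

If $\delta_F(x)=0$, then $F$ is periodic. Otherwise equality holds in \eqref{eq:seg} along $[x,\sigma x]$. The segments $[\sigma^kx,\sigma^{k+1}x]$, $k\in\Z$, then form an invariant geodesic. By \cite{Be}, $F$ is pseudo-Anosov and this geodesic is its axis.
\end{proof}

\begin{proposition}\label{prop:descent}
Suppose that $F$ is not geometric and $x$ is $D$-low. Put $\theta=d^n/\varepsilon_0$. Then there is a $CD$-low path from $x$ to a point at which an obstruction is $\theta$-visible.
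\end{proposition}

\begin{proof}
Suppose that $F$ has degree at least $2$. By Theorem~\ref{thm:sel}, $\Gamma_F$ is nonempty, so an obstruction becomes $\theta$-visible along the orbit of $x$. Follow the orbit path up to the first iterate where this happens. The path is $CD$-low by \eqref{eq:seg} and Propositions \ref{prop:orbit} and \ref{prop:facts}.ii.

Suppose that $F$ is a homeomorphism. By Proposition~\ref{prop:bers}, the depth is unbounded on the component of $\{\delta_F<2D\}$ containing $x$. Follow a path in this component until the systole first drops to $e^{-C'D}$. For large enough $C'$, Proposition~\ref{prop:gap} gives a nonempty invariant multicurve with lengths less than $1/\theta$ at that point. For a homeomorphism, every invariant multicurve is a simple obstruction.
\end{proof}

\begin{proposition}\label{prop:connect}
If $F$ is geometric, then any two $D$-low points $x,x'$ are joined by a $CD$-low path.
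\end{proposition}

\begin{proof}
\emph{Pseudo-Anosov maps.} There is no nonempty invariant multicurve. By Proposition~\ref{prop:gap}, the depth is at most $CD$ on $\{\delta_F<2D\}$. By Proposition~\ref{prop:bers}, every component of this set contains the axis, so the set is connected.

\emph{Periodic maps.} A theorem of Durham \cite{Du} states that every point $z$ lies within distance $C(1+\delta_F(z))$ of the fixed set of $F$. So we may assume that $x$ and $x'$ are fixed points with systole at least $e^{-CD}$. The fixed set is the Teichm\"uller space of the quotient orbifold, and the systoles of a surface and of its quotient are comparable. For small $\eta$, the $\eta$-thick part of this space is connected. The constants are uniform because there are finitely many conjugacy classes of periodic maps. So $x$ and $x'$ are joined by a path of fixed points of depth at most $CD$.

\emph{Maps of type \textup{(G2)}.} No obstruction is ever visible, so by Proposition~\ref{prop:orbit} the orbit paths of $x$ and $x'$ are $CD$-low. Both converge to the fixed point.

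\emph{Maps of type \textup{(G3)}.} Let $Q$ be the postcritical set, and let $\rho\colon\T\to\T(\Sph,Q)\cong\HH$ be the forgetful map. It is a $1$-Lipschitz fibre bundle with connected fibres, and it does not increase lengths of curves. We have $\rho\sigma=A\rho$, where $A$ is the isometry of $\HH$ defined by the matrix of $F$. Write $\delta_A$ for its displacement function. We proceed in four steps.

\emph{Step 1. Every nonempty completely invariant multicurve contains a curve which splits $Q$ into two pairs.}

Otherwise, each of its curves bounds a disc containing at most one point of $Q$. Preimages of such discs are again such discs. The multicurve contains a cycle of curves, each a preimage of the next. Since $F(Q)\subset Q$, either all the corresponding discs meet $Q$ or none does. Points of $Q$ are not critical, so in both cases these discs map with degree one. The cycle and its iterated preimages form a simple obstruction which violates (G3).

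All curves of a multicurve which split $Q$ into pairs have the same slope. So a nonempty completely invariant multicurve can exist only if the matrix has a rational eigenvector, and hence integer eigenvalues.

\emph{Step 2. There is a path-connected $A$-invariant set $\Omega\subset\HH$ containing $\rho x$ and $\rho x'$, on which $\delta_A\le D$, and such that}
\begin{equation}\label{eq:omega}
\rho z\in\Omega,\quad\delta_F(z)\le E,\quad E\ge D\qquad\Longrightarrow\qquad\dep(z)\le CE .
\end{equation}

If the eigenvalues are not integers, take the convex set $\Omega=\{\delta_A\le D\}$. Then \eqref{eq:omega} follows from Step 1 and Proposition~\ref{prop:gap}.

If the eigenvalues are equal, $A$ is the identity or parabolic. If it is the identity, let $\Omega$ be the set of points of depth at most $CD$. If it is parabolic, change coordinates in $\mathrm{PSL}_2(\Z)$ so that $A(\tau)=\tau+u$. Here $u\ne0$ is rational with bounded denominator. The bounds on displacement and depth put $\operatorname{Im}\rho x$ and $\operatorname{Im}\rho x'$ in $[e^{-CD},e^{CD}]$. Let $\Omega$ be the closed horizontal strip between these two points.

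In both cases, points of $\Omega$ have systole at least $e^{-C'D}$. Apply Proposition~\ref{prop:gap} at $z$ with $\theta=e^{C'D}$. The resulting multicurve has no curve splitting $Q$ into pairs, so it is empty by Step 1. This proves \eqref{eq:omega}.

\emph{Step 3. If $\rho z\in\Omega$, then $\delta_F(\sigma^kz)$ decreases to $\delta_A(\rho z)$.}

Let $\delta$ be the limit. We have $\delta\ge\delta_A(\rho z)$, so assume $\delta>0$. By \eqref{eq:omega} the orbit has bounded depth. As in the proof of Proposition~\ref{prop:bers}, we can translate a subsequence of it by pure mapping classes commuting with $F$, so that it converges to a point $w$. Then $\delta_A(\rho w)=\delta_A(\rho z)$, and $\delta_F(\sigma^jw)=\delta$ for all $j\ge0$.

Let $q$ be the quadratic differential of the Teichm\"uller map from $w$ to $\sigma w$. The lift of this map by $F^j$ has the same dilatation, so it is extremal. By Teichm\"uller's uniqueness theorem, the pullback of $q$ by $F^j$ has poles only at marked points. A pole of $q$ outside $Q$ would give $(\deg F)^j$ poles of that pullback, which is impossible for large $j$. So all poles of $q$ lie in $Q$. The Teichm\"uller map is then extremal relative to $Q$, and $\delta=\delta_A(\rho w)$.

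\emph{Step 4.} Join $x$ to $x'$ by a path $\beta$ in $\rho^{-1}(\Omega)$. By Step 3 and Dini's theorem, $\delta_F\le2D$ on $\sigma^k\beta$ for large $k$. By \eqref{eq:omega}, this path is $CD$-low, and so are the orbit paths from $x$ to $\sigma^kx$ and from $x'$ to $\sigma^kx'$.
\end{proof}

\section{Lifting paths from a stratum}\label{sec:lift}

Choose one multicurve in each $G$-orbit, and call these finitely many multicurves \emph{standard}. Fix a standard multicurve $\Gamma$, and let $K\subset G$ be its stabilizer. Distinct curves of $\Gamma$ separate $P$ differently, so $K$ fixes each of them. There is a central extension
\[
1\to N\to K\to G_\Gamma\to1,
\]
where $N\cong\Z^\Gamma$ is generated by the Dehn twists about $\Gamma$. We write $\hat k$ for the image of $k\in K$, and put $|\hat k|=\dist(o_\Gamma,\hat ko_\Gamma)$. For $t\in N$, let $|t|_\infty$ be the largest absolute value of its exponents. By Minsky's theorem,
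\begin{equation}\label{eq:minsky}
\min_{t\in N}|kt|\asymp|\hat k|,\qquad |t|\asymp\log(1+|t|_\infty),
\end{equation}
where $\asymp$ means comparable up to additive and multiplicative constants.

Let $\B_\Gamma$ be the set of maps for which $\Gamma$ is completely invariant. For $f\in\B_\Gamma$ put $|f|_\Gamma=\dist(o_\Gamma,\sigma_{f,\Gamma}o_\Gamma)$. This depends only on the coset $fN$.

The set $\B_\Gamma$ is a finite union of cosets $bK$. Indeed, if $b_ig\in\B_\Gamma$, then $g$ carries $\Gamma$ to its preimage under $b_i$. For $f=bk$ we have $|f|=|k|+O(1)$ and $|f|_\Gamma=|\hat k|+O(1)$. So \eqref{eq:minsky} gives
\begin{equation}\label{eq:reduced}
\min_{t\in N}|ft|\asymp|f|_\Gamma .
\end{equation}

\begin{proposition}\label{prop:lift}
Let $f\in\B_\Gamma$ with $|f|\le E$, and let $k\in K$. Suppose that $o_\Gamma$ and $\hat ko_\Gamma$ are joined in $\St_\Gamma$ by a path which is $E$-low for $\sigma_{f,\Gamma}$.
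\begin{enumerate}
\item[i.] There is $f'\in f^kN$ with $f\sim_{CE}f'$.
\item[ii.] If also $|f^k|\le E$, then $f\sim_{CE}f^k$.
\end{enumerate}
\end{proposition}

\begin{proof}
In each coset $hN\subset\B_\Gamma$ choose a map $\bar h$ with $|\bar h|$ minimal. Write $h=\bar h\,t(h)$ with $t(h)\in N$, and use additive notation in $N$. Since $N$ is central in $K$, we have $(ht)^g=h^gt$ for $g\in K$ and $t\in N$. Hence $K$ acts by conjugation on the cosets, and
\begin{equation}\label{eq:cocycle}
t(h^g)=t(h)+t(\bar h^{\,g}).
\end{equation}

Let $E'=C_1E$, with $C_1$ a large constant. Form a graph whose vertices are the cosets $hN$ with $|h|_\Gamma\le E'$. For each $g\in K$ with $|g|\le E'$ such that $hN$ and $h^gN$ are both vertices, draw an edge from $hN$ to $h^gN$ with label $t(\bar h^{\,g})$. The edge for $g^{-1}$ goes back and has the opposite label.

By \eqref{eq:minsky} and \eqref{eq:reduced}, there is $W=e^{CE}$ which bounds the number of vertices, the $|\cdot|_\infty$-norms of all labels, and $|t(h)|_\infty$ for every $h\in\B_\Gamma$ with $|h|\le E$.

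A walk starting at $fN$ defines a chain of conjugations starting at $f$. By \eqref{eq:cocycle}, the coordinate $t$ changes along the chain by the sum of the labels. A map $h$ in a vertex coset satisfies $|h|\le CE+C\log(1+|t(h)|_\infty)$. So the chain is admissible for $\sim_{CE}$ as long as the partial sums of the labels have norm at most $CW^2$.

We claim that there is a walk from $fN$ to $f^kN$ along which the conjugators multiply to $k$. Choose points $s_0=o_\Gamma,\dots,s_p=\hat ko_\Gamma$ on the given path, with consecutive distances at most $1$. Choose $\hat k_j\in G_\Gamma$ with $\dist(s_j,\hat k_jo_\Gamma)\le E$, where $\hat k_0=1$ and $\hat k_p=\hat k$. The points $\hat k_jo_\Gamma$ have displacement at most $3E$, and $|\hat k_j^{-1}\hat k_{j+1}|\le3E$.

By \eqref{eq:minsky}, these increments have lifts to $K$ of norm at most $E'$. The lifts define a walk, and their product differs from $k$ by an element of $N$. That element is a product of Dehn twists about $\Gamma$ and their inverses. These are edges too, since conjugation by them does not change $|\cdot|_\Gamma$. This proves the claim.

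Take a spanning tree of the component of $fN$. The path in the tree from $fN$ to $f^kN$ has fewer than $W$ edges. Following it proves i.

For ii, the walk in the claim has total label $t(f^k)-t(f)$. Subtract from this the total label of the tree path, and call the result $w$. Then $|w|_\infty\le3W^2$. Moreover $w$ is the total label of a closed walk. It is therefore a sum $v_1+\dots+v_l$, where each $v_i$ is the total label of a fundamental cycle of the tree, based at $fN$ and traversed in one of its two directions. Each such cycle has fewer than $2W$ edges, so $|v_i|_\infty\le2W^2$.

The Steinitz lemma \cite{GS} states that vectors of norm at most $V$ in an $m$-dimensional normed space, with sum zero, can be ordered so that all partial sums have norm at most $mV$. Apply it to $v_1,\dots,v_l,-w$, and then delete $-w$. We obtain an order of the $v_i$ in which all partial sums have norm at most $CW^2$.

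Traverse the cycles in this order, and then follow the tree path. The resulting chain ends at a map in the coset $f^kN$ whose $t$-coordinate is $t(f^k)$. That map is $f^k$.
\end{proof}

\begin{remark}
The chain in part ii need not multiply to the given conjugator $k$. This cannot be avoided. If every conjugator could be factored through small conjugates and small mapping classes, then centralizers of Thurston maps would be finitely generated. Bartholdi and Dudko \cite{BD2} give an example where this fails.
\end{remark}

\section{Proofs of the peak reduction and complexity theorems}\label{sec:proofs}

\begin{proposition}\label{prop:reach}
If $|f|\le D$, then $f\sim_{CD}f'$ for some $f'$ such that $\Gamma^*(f')$ is standard.
\end{proposition}

\begin{proof}
Suppose that $|f|\le E$, that a standard multicurve $\Gamma$ is a simple obstruction for $f$, and that the first-return map $F_a$ of some principal component is not geometric. We show that $f\sim_{CE}f'$, where $f'$ has a standard simple obstruction with more curves than $\Gamma$.

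By \eqref{eq:reduced}, $o_\Gamma$ is $CE$-low. Let $x$ be the tuple of its principal coordinates. By Proposition~\ref{prop:iota}, a $CE$-low path joins $o_\Gamma$ to $\iota(x)$. Now move $x_a$ along the path of Proposition~\ref{prop:descent}, keep the other principal coordinates fixed, and apply $\iota$. We obtain a $CE$-low path from $o_\Gamma$ to a point $s$. At $s_a$, some nonempty simple obstruction of $F_a$ has lengths less than $\varepsilon_0/d^n$.

Let $\Gamma'$ be the union of $\Gamma$, this obstruction, and all its iterated preimages under $f$. In each other component, the new curves are preimages of the new curves in its image component. So $\Gamma'$ is a multicurve, and it is a simple obstruction for $f$. By the definition of $\iota$, all curves of $\Gamma'\setminus\Gamma$ are shorter than $\varepsilon_0$ at $s$.

Apply Proposition~\ref{prop:facts}.iii in each component. It gives $k\in K$ such that $\dist(s,\hat ko_\Gamma)\le CE$ and $k^{-1}(\Gamma'\setminus\Gamma)$ has bounded length at $o_\Gamma$. Extend the path to $\hat ko_\Gamma$. By Proposition~\ref{prop:lift}.i, $f\sim_{CE}f''$ for some $f''\in f^kN$.

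Twisting about $\Gamma$ does not affect the preimages of curves disjoint from $\Gamma$. So $k^{-1}\Gamma'$ is a simple obstruction for $f''$. It belongs to a finite list of multicurves, and one more conjugation, of bounded norm, makes it standard.

Start with $\Gamma=\emptyset$ and repeat this step. It can be performed at most $n-3$ times. We reach a map $f'\sim_{CD}f$ with a standard simple obstruction whose first-return maps are all geometric. By Proposition~\ref{prop:star}, this obstruction contains $\Gamma^*(f')$. A last conjugation of bounded norm makes $\Gamma^*(f')$ standard.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:peak}]
By Proposition~\ref{prop:facts}.i, $|f|$ and $|f'|$ are at most $D=C\log L$. After conjugating $f'$ by one of finitely many coset representatives of $G$ in $\Mod$, we may assume that $f'=f^g$ with $g\in G$.

By Proposition~\ref{prop:reach} we may also assume that $\Gamma^*(f)$ and $\Gamma^*(f')$ are standard. The cost is replacing $D$ by $CD$, and the conjugations used are pure. These two multicurves lie in one $G$-orbit, so they are equal to the same standard multicurve $\Gamma$. Hence $f'=f^k$ with $k\in K$.

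By \eqref{eq:reduced}, the points $o_\Gamma$ and $\hat ko_\Gamma$ are both $CD$-low for $\sigma_{f,\Gamma}$. All first-return maps along $\Gamma$ are geometric. By Proposition~\ref{prop:connect}, corresponding principal coordinates of the two points are joined by $CD$-low paths. By Proposition~\ref{prop:iota}, the two points themselves are joined by a $CD$-low path. Proposition~\ref{prop:lift}.ii now gives $f\sim_{CD}f'$.

All maps and conjugators in this chain have size at most $L^C$. After deleting repetitions, its length is at most the number of maps of that size, which is polynomial in $L$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:alg}]
Let $L$ bound the number of cells in the given diagrams, and put $\Lambda=L^C$ with $C$ large. Form the graph whose vertices are the maps of size at most $\Lambda$, and whose edges are the conjugations by mapping classes of size at most $\Lambda$. By Proposition~\ref{prop:code}, this graph, enlarged if convenient by a bounded factor in $\Lambda$, can be built in polynomial time.

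By Theorem~\ref{thm:peak}, two maps of size at most $CL$ are equivalent if and only if they lie in the same component. A path between them expresses an equivalence as a product of mapping classes. This proves i.

Order the maps $b_ig$ first by the sum of the normal coordinates of $g(\Delta)$, and then lexicographically. The least map equivalent to $f$ has size at most $CL$. It is therefore the least vertex in the component of $f$. This proves ii.

The marked rational maps of degree $d$ with $n$ marked points form finitely many connected families, on each of which the Thurston class is constant. So they represent only finitely many Thurston classes. Comparing $f$ with one representative of each proves iii.

In case iv, $\Gamma_f$ is nonempty by Theorem~\ref{thm:sel}. By Proposition~\ref{prop:reach}, some vertex $f^g$ in the component of $f$ has a standard multicurve $\Gamma$ as an obstruction. Testing the finitely many standard multicurves at each vertex takes polynomial time. Then $g\Gamma$ is an obstruction for $f$, and it is returned with $g$ written as a product.
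\end{proof}

\section{An effective form of Thurston's theorem}\label{sec:eff}

In this section $d$ and $n$ vary, and all constants are absolute. We need two crude estimates for a point $x$ with $\sys x\ge e^{-E}$.
\begin{enumerate}
\item[(a)] Every point with systole at least $e^{-E}$ lies within distance $n^cE$ of $\Mod\cdot x$.
\item[(b)] At most $\exp(n^cE)$ mapping classes $g$ satisfy $\dist(x,gx)\le E$.
\end{enumerate}
Estimate (a) is a weak form of the bound in \cite{RT} for the diameter of the thick part of moduli space.

For (b), take a pants decomposition of $x$ with lengths $O(n)$ \cite{Bu}, and a shortest dual curve for each pants curve. The images of these $2n-6$ curves determine $g$ up to at most $n!$ choices. Each image has length at most $\exp(n^cE)$. So do its Dehn--Thurston coordinates, after increasing $c$.

\begin{proof}[Proof of Theorem~\ref{thm:eff}]
Put $x_j=\sigma_f^jx$. If $f$ is obstructed, then $\Gamma_f$ is nonempty by Theorem~\ref{thm:sel}. In that case let $k$ be the first index such that an obstruction is $1$-visible at $x_k$. Otherwise the orbit converges to a fixed point, and we choose $k$ so that $x_k$ is within distance $1$ of it.

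By Proposition~\ref{prop:orbit} and (a), there are $E=(dn)^cD$ and $g_j\in\Mod$, with $g_0=1$, such that $\dist(x_j,g_jx)\le E$ for $j\le k$. Then $\delta_{f^{g_j}}(x)\le3E$ and $\dist(g_jx,g_{j+1}x)\le3E$.

We count the maps $h\in\B$ with $\delta_h(x)\le3E$. An orbit $hG$ is determined by the monodromy of $h$ and the position of $P$ in $h^{-1}(P)$. So there are at most $(d!\,dn)^n$ orbits. If $h$ and $hg$ both have displacement at most $3E$ at $x$, then $\dist(x,gx)\le12E$. By (b), the number of such maps is at most $H=\exp((dn)^cD)$, with a larger $c$.

Whenever $f^{g_i}=f^{g_j}$ with $i<j$, delete the terms with indices in $(i,j]$, and multiply the later terms on the left by $g_ig_j^{-1}$. This element commutes with $f$. So neither the remaining conjugates nor the distances between consecutive points change. We end with a sequence of at most $H$ terms. Its last term $g$ satisfies $f^g=f^{g_k}$ and $\dist(x,gx)\le3EH$.

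The map $f^{g_k}$ has either a fixed point within distance $E+1$ of $x$, or an obstruction with lengths at most $e^{2E}$ at $x$. Transporting it by $g$ gives a fixed point of $\sigma_f$ within distance $3EH+E+1$ of $x$, or an obstruction for $f$ with lengths at most $\exp(2E+6EH)$ at $x$. Increasing $c$ once more proves the theorem.
\end{proof}

\end{document}
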